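# Efficient estimation of the jump activity index of an Itô semimartingale, and a phase transition under rough volatility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well the Blumenthal–Getoor index $\beta$ can be estimated from $n$ observations of an Itô semimartingale whose volatility and jump intensities are unknown stochastic processes of regularity $H$. If $H>\beta/4$, we construct an estimator with the optimal rate $(\log n/n)^{\beta/4}$ and the optimal asymptotic variance. This covers semimartingale volatility for every $\beta\in(0,2)$. If $H<\beta/4$, that rate is impossible, and the minimax rate is exactly $n^{-\beta(1+H)/(4+\beta)}$. We also find the exact minimax rate for integrated volatility over the Jacod–Reiß class.

## 1. Introduction and results

We observe $X_{ih}$, $0\le i\le n$, where $h=1/n$. Put $\Delta_iX=X_{(i+1)h}-X_{ih}$ and $\tau=\sqrt{h\log n}$. Conditioning on $\mathcal F_t$ is written $E_t$, $P_t$.

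### Previous results

For estimating $\beta$ in the presence of a Brownian component, the following was known.

- Aït-Sahalia and Jacod [1] obtained the rate $n^{-\beta/10}$ for Itô semimartingales. Jing, Kong, Liu and Mykland [11] improved it to $n^{-\beta/8}$.
- The rate $n^{-\beta/4+\epsilon}$ was obtained by Reiß [14] for Lévy processes, and by Bull [5] when the volatility is an Itô semimartingale. The benchmark $n^{-\beta/4}$ comes from Fisher information calculations in [2].
- Mies [13] attained $(\log n/n)^{\beta/4}$ for Lévy processes and conjectured that it is optimal.
- Bayraktar and Clément [4] proved this conjecture through local asymptotic normality for Brownian motion plus a symmetric stable process. They also attained the rate for stochastic differential equations with parametric diffusion and jump coefficients.

For latent stochastic volatility, Bull's bound is to my knowledge the best available. Neither the exact rate nor the efficient variance was known, nor whether regularity of the volatility is needed at all.

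### The model

Let $X$ be an Itô semimartingale on $[0,1]$ with spot characteristics $(b_t,c_t,F_t)$ for the truncation $x1_{|x|\le1}$. Let
$$\nu_\beta^\pm(dx)=\beta|x|^{-1-\beta}1_{\pm x>0}\,dx .$$
We drop the subscript when it is the true index.

Fix $K\ge16$, $\gamma\in(0,1/2)$ and $H\in[0,1/2]$. We say that $X\in\mathcal C(\beta,H)$ if there are processes $a^\pm\ge0$ such that $\theta_t=(c_t,a_t^+,a_t^-)$ is progressively measurable and, with $a_t=a_t^++a_t^-$:

- **(A1)** $|b_t|+a_t\le K$ and $1/K\le c_t\le K$.
- **(A2)** $|F_t(\{y:\pm y>x\})-a_t^\pm x^{-\beta}|\le Kx^{-\gamma\beta}$ for $0<x\le1$.
- **(A3)** $E_t\big[(|\theta_{t+s}-\theta_t|-Ks^H)_+^2\big]\le Ks$, where $|\cdot|$ is the maximum norm.

Condition (A2) is a time-varying version of the one-index condition in [13]. Condition (A3) allows $\theta$ to be the sum of a process with $H$-Hölder paths and an Itô semimartingale with bounded characteristics and jumps. Leverage, common jumps of price and volatility, and asymmetric jumps are all permitted. Classical stochastic volatility models have $H=1/2$. For $H=0$, (A3) is void.

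Let $\Omega_K=\{\int_0^1a_t\,dt\ge1/K\}$, and define
$$\tau_t=\sqrt{(2-\beta)c_t\,h\log n},\qquad N_n=\int_0^1a_t\tau_t^{-\beta}\,dt .$$
Asymptotically, $N_n$ is the number of jumps with $|\Delta X_t|>\tau_t$. On $\Omega_K$ it has order $(n/\log n)^{\beta/2}$.

### New results

**Theorem 1 (efficiency when $H>\beta/4$).** Let $B\subset(0,4H)$ be a compact interval.

(a) There are explicit statistics $\hat\beta,\hat N$, depending only on $B$, $H$ and the data, with the following property. For all $\beta\in B$ and $X\in\mathcal C(\beta,H)$, on the event $\{\int_0^1a_t\,dt>0\}$,
$$\frac{\sqrt{N_n}}{\beta}(\hat\beta-\beta)\to\mathcal N(0,1)\ \text{ stably in law},\qquad \hat N/N_n\xrightarrow{P}1 .$$

(b) The variance is optimal. Let $\beta$ be interior to $B$, and let $c>0$, $a^\pm\ge0$ be deterministic $H$-Hölder functions with $\int a>0$. Put $\beta_u=\beta(1+u/\sqrt{N_n})$. Let $E_{n,u}$ refer to the process with characteristics
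$$\Big(0,\ c_t,\ \tau_t^{\beta_u-\beta}\big(a_t^+\nu^+_{\beta_u}+a_t^-\nu^-_{\beta_u}\big)\Big).$$
Every sequence of estimators $T_n$ satisfies
$$\liminf_{R\to\infty}\,\liminf_{n\to\infty}\,\sup_{|u|\le R}E_{n,u}\Big[\frac{N_n}{\beta^2}(T_n-\beta_u)^2\wedge4R^2\Big]\ge1,$$
and $\hat\beta$ attains equality.

Thus $\hat\beta$ has the variance of a Hill estimator [8] that sees exactly the jumps above $\tau_t$. Part (a) extends by localization to any process that agrees with members of these classes on events of probability arbitrarily close to one.

**Theorem 2 (minimax rate when $H<\beta/4$).** Put $r_n(\beta)=n^{-\beta(1+H)/(4+\beta)}$.

(a) For each compact interval $B\subset(4H,2)$ there is an estimator whose error on $\Omega_K$ is $O_P(r_n(\beta))$, uniformly over $\beta\in B$ and $X\in\mathcal C(\beta,H)$.

(b) Let $\beta\in(4H,2)$. For large $n$ there are $X^n\in\mathcal C(\beta,H)$ and a Lévy process $\tilde X^n\in\mathcal C(\beta_n,H)$, both with $P(\Omega_K)=1$, such that $|\beta_n-\beta|\asymp r_n(\beta)$ and the laws of the observations are within total variation distance $1/3$.

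Hence $r_n$ is the minimax rate. In particular, with no time regularity the optimal rate is $n^{-\beta/(4+\beta)}$. The obstruction is that rough volatility can react to jumps and imitate a different index.

A related obstruction settles the rate problem for integrated volatility $C_1=\int_0^1c_t\,dt$. Let $\mathcal S_A^r$ be the class of Itô semimartingales with
$$|b_t|+c_t+\int(|x|^r\wedge1)F_t(dx)\le A .$$
For $1<r<2$, Jacod and Reiß [9] proved the lower bound $(n\log n)^{-(2-r)/2}$, attained it for Lévy processes, and left the full class open. Liu [12] recently raised the lower bound to $n^{-(2-r)/2}$. The upper bound in [9] is $n^{-(2-r)/2+\epsilon}$.

**Theorem 3.** For $1\le r<2$ and $A>0$, the minimax rate for $C_1$ over $\mathcal S_A^r$ is $(\log n/n)^{(2-r)/2}$.

**Scope.** At the boundary $H=\beta/4$, our bounds (3.1) and Section 5 give the exponent $\beta/4$ but not the exact rate. The results are asymptotic and concern noise-free data.

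**Borrowed ideas.** The weights in Section 3 are Bull's [5]. Smooth thresholds appear in [11, 13]. The level $\tau_t$ is implicit in [2] and occurs as an optimal truncation level in [6]. Estimating the terms of a Taylor expansion by products of separate estimates is a standard device, see [15]. Liu [12] also uses characteristics that react within a sampling interval, for different lower bounds.

**Conventions.** The constants $C$ and $\zeta>0$ may change from line to line, and $n$ is large. In Sections 2–4, constants and the symbols $O_P,o_P$ are uniform over $\beta\in B$ and $X\in\mathcal C(\beta,H)$. We write $\lesssim$ for an inequality up to a factor $C(\log\log n)^C$, and $\preceq$ for one up to $C(\log n)^C$. The variable $\mathsf N$ is standard normal, with density $\varphi$. Ratios with zero denominator are defined arbitrarily.

## 2. Freezing the characteristics

For a random variable $\xi\ge0$ and $x\ge2Ks^H$, (A3) gives
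$$
\begin{gathered}
E_t[|\theta_{t+s}-\theta_t|\xi]\le Ks^HE_t\xi+(KsE_t\xi^2)^{1/2},\\
E_t|\theta_{t+s}-\theta_t|^2\le Cs^{2H},\qquad P_t(|\theta_{t+s}-\theta_t|>x)\le4Ks/x^2 .
\end{gathered}\tag{2.1}
$$
By Jensen's inequality, the last bound also holds for an average of absolute increments over intervals of length at most $s$ lying after $t$.

Fix integers $1\le j\le m$, a time $t$, and an $\mathcal F_t$-measurable scale $\rho\in[n^{-1/2},n^{-1/3}]$. Put
$$Y_s=\frac{X_{t+sh}-X_t}{\rho},\qquad\varepsilon=\frac h{\rho^2},\qquad q=h\rho^{-\beta},\qquad\bar q=h\rho^{-(\beta\vee1)}\log n .$$
Then $q\le\bar q\le\min(\varepsilon,\sqrt q)$ and $\varepsilon\le1$.

Let $|g|_l=\max_{i\le l}\|g^{(i)}\|_\infty$ and $\|g\|=|g|_{2m+2}+\int|g'|$. A *test function* is a smooth $g$ with $g(0)=0$ and $g'$ compactly supported. A *threshold function* is a test function vanishing on $[-1,1]$.

Define commuting operators $\mathcal D=(\mathcal D_0,\mathcal D_+,\mathcal D_-)$ by
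$$\mathcal D_0g=\tfrac\varepsilon2g'',\qquad\mathcal D_\pm g=q\,\mathcal K_\pm g\mp d\,g',\qquad d=q\int_1^{1/\rho}x\,\nu^+(dx)\le C\bar q,\tag{2.2}$$
where
$$\mathcal K_\pm g(y)=\int\big[g(y+x)-g(y)-xg'(y)1_{|x|\le1}\big]\nu^\pm(dx),\qquad|\mathcal K_\pm g|_l\le C|g|_{l+2}.$$

The instantaneous generator of $Y$ is $\mathcal A_s=\theta_{t+sh}\cdot\mathcal D+\mathcal R_s$. Here $\mathcal R_s$ comes from the drift $b$ and the signed measure $\tilde F=F-a^+\nu^+-a^-\nu^-$. Whenever $\|g\|<\infty$,
$$|\mathcal R_sg(y)|\le C\|g\|h\rho^{-\gamma\beta}+C(h/\rho)|g'(y)|.\tag{2.3}$$
Indeed, jumps of $X$ larger than one in modulus contribute at most $Ch\|g\|$. By Fubini's theorem, jumps in $(0,1]$ contribute
$$\frac h\rho\int_0^1[g'(y+x/\rho)-g'(y)]\,\tilde F((x,1])\,dx .$$
Since $|\tilde F((x,1])|\le2Kx^{-\gamma\beta}$ and $\gamma\beta<1$, this obeys (2.3). Negative jumps are treated in the same way.

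Conditionally on the original probability space, let $Z$ be a Lévy process with generator $\theta_t\cdot\mathcal D$ and semigroup $\Pi_s$. For $s+u\le j$, view $V=Y_s+Z_u$ as the terminal value of a process that follows $Y$ and then $Z$. Let $V^c$ be its continuous martingale part, so that $\langle V^c\rangle\le C\varepsilon$.

A jump larger than one has conditional probability $O(q)$. The compensated smaller jumps have variance $O(q)$, and the remaining drift is $O(\bar q)$. Hence $E_t[(V-V^c)^2\wedge1]\le Cq$. For $0<x<1$ it follows that
$$
\begin{gathered}
E_t[V^2\wedge1]\le C\varepsilon,\qquad E_t[V^4\wedge1]\le C(\varepsilon^2+q),\\
P_t(|V|>1)\le P_t(|V^c|>1-x)+Cq/x^2 .
\end{gathered}\tag{2.4}
$$

**Lemma 1.** Let $Q\ge q$ be $\mathcal F_t$-measurable, with $P_t(|Y_s+Z_u|>1)\le Q$ whenever $s+u\le j$.

(a) For a test function $g$, $\ |E_tg(Y_j)-\Pi_jg(0)|\le C\|g\|\varepsilon(h^H+\rho)$.

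(b) For a threshold function $g$,
$$E_tg(Y_j)=\Pi_jg(0)+q\sum_\pm\big[\alpha_j^\pm\nu^\pm(g)+\tilde\alpha_j^\pm\nu^\pm(g')\big]+O\Big(\|g\|Q\big[\varepsilon h^H+(\varepsilon+n^{-\zeta})\rho^{\beta/2}\big]\Big).$$
Here $\alpha_j^\pm=E_t\int_0^j(a^\pm_{t+sh}-a_t^\pm)\,ds=O(h^H)$. The variables $\tilde\alpha_j^\pm=O(h^H\sqrt\varepsilon)$ do not depend on $g$.

(c) For a threshold function $g$, let $M(g)$ be $\sum_{s\le1}g(\Delta Y_s)$ minus its compensator. Then
$$E_t[(g(Y_1)-M(g))^2]\le C\|g\|^2\varepsilon Q .$$

*Proof.* Put $V_s=Y_s+Z_{j-s}$. Itô's formula for $\Pi_{j-s}g(Y_s)$ gives
$$E_tg(Y_j)-\Pi_jg(0)=\int_0^jE_t\big[(\theta_{t+sh}-\theta_t)\cdot\mathcal Dg(V_s)+\mathcal R_s\Pi_{j-s}g(Y_s)\big]ds .$$
Since $\|\Pi_ug\|\le\|g\|$, part (a) follows from (2.1)–(2.3).

For (b), note that on $[-1,1]$ we have $\mathcal D_0g=0$ and $\mathcal D_\pm g=q\mathcal K_\pm g$. Put $\xi(y)=\varepsilon1_{|y|>1}+q(y^2\wedge1)$. Expanding $\mathcal K_\pm g$ at zero gives, for all $y$,
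$$\mathcal D_0g(y)=O(\|g\|\xi(y)),\qquad\mathcal D_\pm g(y)=q\nu^\pm(g)+q\nu^\pm(g')\,y1_{|y|\le1}+O(\|g\|\xi(y)).$$
The explicit terms produce $\alpha_j^\pm$ and
$$\tilde\alpha_j^\pm=E_t\int_0^j(a^\pm_{t+sh}-a_t^\pm)V_s1_{|V_s|\le1}\,ds,$$
which is bounded by Cauchy–Schwarz and (2.4).

Also by (2.4), $E_t\xi(V_s)\le C\varepsilon Q$ and $E_t\xi(V_s)^2\le C\varepsilon^2Q$. So by (2.1) the $\xi$ terms contribute at most $C\|g\|\varepsilon(h^HQ+\sqrt{hQ})$, and $\sqrt{hQ}\le Q\rho^{\beta/2}$. By (2.3), the $\mathcal R$ term is at most
$$C\|g\|(h\rho^{-\gamma\beta}+Qh/\rho)\le C\|g\|Q\rho^{\beta/2}n^{-\zeta}.$$

For (c), Itô's formula writes $g(Y_1)-M(g)$ as $\int_0^1\mathcal A_sg(Y_s)\,ds$ plus a martingale. We have $|\mathcal A_sg(y)|\le C\|g\|(q+\varepsilon1_{|y|>1})$, so the integral has second moment at most $C\|g\|^2(q^2+\varepsilon^2Q)$. The continuous martingale part has variance at most $C\|g\|^2\varepsilon Q$. The integrand of the jump part satisfies
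$$|g(y+x)-g(y)-g(x)|\le C\|g\|(|x|\wedge1)(|y|\wedge1),$$
so the jump part has variance at most $C\|g\|^2q\varepsilon$. ∎

## 3. Coarse thresholds and proof of Theorem 2(a)

Fix $\iota>0$, $m\ge1/\iota$, and a deterministic $\rho\in[n^{-1/2+\iota},n^{-1/3}]$. Define
$$\Gamma_i(g)=\sum_{j=1}^mw_j\,g\Big(\frac{X_{(i+j)h}-X_{ih}}\rho\Big),\qquad w_j=\frac{(-1)^{j+1}}j\binom mj .$$
The binomial theorem gives $\sum_jw_jj^l=1_{l=1}$ for $1\le l\le m$. Any sum of the variables $\Gamma_i-E_{ih}\Gamma_i$ splits into $m$ martingales according to $i\bmod m$.

**Lemma 2.** For a fixed test function $g$,
$$E_{ih}\Gamma_i(g)=\theta_{ih}\cdot\mathcal Dg(0)+O(\varepsilon(h^H+\rho)).$$
For a fixed threshold function $g$, we have $E_{ih}[|\Gamma_i(g)|+\Gamma_i(g)^2]\le Cq$ and
$$q^{-1}E_{ih}\Gamma_i(g)=\sum_\pm\big[\bar a_i^\pm\nu^\pm(g)+\bar\alpha_i^\pm\nu^\pm(g')\big]+O(\varepsilon h^H+\rho^{\beta/2}).$$
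Here $\bar a_i^\pm=E_{ih}\sum_jw_j\int_0^ja^\pm_{(i+s)h}\,ds=a^\pm_{ih}+O(h^H)$, and $\bar\alpha_i^\pm=O(h^H\sqrt\varepsilon)$ does not depend on $g$.

*Proof.* Taylor's formula in time gives
$$\sum_jw_j\Pi_jg(0)=\theta_{ih}\cdot\mathcal Dg(0)+O(\varepsilon^{m+1}),$$
and $\varepsilon^m\le n^{-2}$. Recall the exponential inequality
$$P_t(|V^c|>x,\ \langle V^c\rangle\le v)\le2e^{-x^2/(2v)}.$$
Since $\varepsilon\le n^{-2\iota}$, this and (2.4) allow $Q=Cq$. Now apply Lemma 1. ∎

Fix a nonzero smooth even $\chi\ge0$ supported in $\{1\le|x|\le2\}$. Let $\mathcal Eg(x)=xg'(x)$, and set
$$U_l=\sum_{i=0}^{n-m}\Gamma_i(\mathcal E^l\chi),\qquad\tilde\beta(\rho)=\frac{U_1}{U_0}-\frac{U_2}{U_0}+\Big(\frac{U_1}{U_0}\Big)^2,$$
projected onto $B$. We claim that, for any $H$, on $\Omega_K$,
$$\tilde\beta(\rho)-\beta=O_P\big(h^{1+H}\rho^{-2}+\rho^{\beta/2}\big).\tag{3.1}$$

Integration by parts gives
$$\nu^\pm(\mathcal E^l\chi)=\beta^l\nu^+(\chi),\qquad\nu^\pm\big((\mathcal E^l\chi)'\big)=(\beta+1)^l\nu^\pm(\chi').$$
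By Lemma 2 and the martingale splitting, for $l=0,1,2$,
$$\rho^\beta U_l=A_n\beta^l+A_n'(\beta+1)^l+O_P(\varepsilon h^H+\rho^{\beta/2}),$$
where $A_n=\nu^+(\chi)\,h\sum_i(\bar a_i^++\bar a_i^-)$ and $|A_n'|\le Ch^H\sqrt\varepsilon$.

Removing the conditional expectations in $\bar a_i^\pm$ changes $A_n$ by $O_P(n^{-1/2})$. Since $\sum_jjw_j=1$, we get $A_n=\nu^+(\chi)\int_0^1a_t\,dt+o_P(1)$.

Put $\pi=A_n'/(A_n+A_n')$. Up to the error in (3.1),
$$U_1/U_0=\beta+\pi,\qquad U_2/U_0=\beta^2+2\beta\pi+\pi,$$
and hence $\tilde\beta(\rho)=\beta+\pi^2$. Since $\pi^2=O_P(\varepsilon h^{2H})$, this proves (3.1).

*Proof of Theorem 2(a).* Let $\rho_*(z)=n^{-2(1+H)/(4+z)}$. At $\rho_*(\beta)$, both terms in (3.1) equal $r_n(\beta)$. Choose $\iota$ with $2(1+H)/(4+z)\le1/2-2\iota$ on $B$.

The pilot $z=\tilde\beta(n^{-1/3})$ converges at a polynomial rate, so $\rho_*(z)/\rho_*(\beta)\to1$ in probability. Let $\hat\rho$ be $\rho_*(z)$ rounded to a power of two. With probability tending to one on $\Omega_K$, $\hat\rho$ takes one of at most three deterministic values comparable to $\rho_*(\beta)$. Applying (3.1) to each gives the result for $\tilde\beta(\hat\rho)$. ∎

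## 4. The efficient estimator and proof of Theorem 1(a)

At the threshold $\tau_t$ we have $\varepsilon\asymp1/\log n$, so a fixed number of time scales cannot remove the bias. Instead we expand around a Gaussian law with a locally estimated variance. This expansion proceeds in polynomially small quantities, and we estimate its terms from earlier blocks of data.

### 4.1 Construction

Choose $\iota>0$ with $20\iota\le\min(z/4,\,H-z/4)$ for all $z\in B$. Set
$$m=\lceil4/\iota\rceil,\qquad k=\lceil n^{6\iota}\rceil,\qquad\rho_0=n^{-1/2+\iota},\qquad\eta=1/\log\log n .$$
Write $\varepsilon_0,q_0$ for $\varepsilon,q$ at scale $\rho_0$. For the analysis put $p=n^{\beta/2-1}$. Then
$$
\begin{gathered}
p\le n^{-40\iota},\qquad pn^{-2\iota}\le q_0\le p,\qquad\rho_0^{2-\beta}\le pn^{2\iota},\\
(kh)^H+\rho_0\le Cn^{-\beta/4-17\iota},\qquad\rho_0^{\beta/2}\le n^{-\beta/4+\iota}.
\end{gathered}\tag{4.1}
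$$
By (3.1), the pilot $\tilde\beta=\tilde\beta(\rho_0)$ has error $O_P(n^{-\beta/4+\iota})$ on $\Omega_K$.

**Spot estimates.** Block $\ell$ is the interval $(\ell kh,(\ell+1)kh]$. Let $\bar\Gamma_\ell(g)$ be the average of $\Gamma_i(g)$, at scale $\rho_0$, over $\ell k\le i\le(\ell+1)k-m$.

Let $\chi_\pm=\chi1_{\pm x>0}$. Let $\chi_0$ be smooth, even, compactly supported and equal to $x^2$ on $[-1,1]$. For a trial index $z\in B$ put
$$\hat a_\ell^\pm(z)=\frac{\bar\Gamma_\ell(\chi_\pm)}{h\rho_0^{-z}\nu_z^+(\chi)},\qquad\bar c_\ell=\frac{\bar\Gamma_\ell(\chi_0)}{\varepsilon_0},\qquad\hat c_\ell(z)=\bar c_\ell-\rho_0^{2-z}\nu_z^+(\chi_0)\sum_\pm\hat a_\ell^\pm(z).$$

**Thresholds.** Let $\kappa$ be the smallest multiple of $\eta$ exceeding $2-\tilde\beta+11\eta$. For $\ell>m$, let $\check c_\ell$ be the projection of $\bar c_{\ell-m-1}$ onto $[\eta,1/\eta]$. Put
$$\rho_\ell=\sqrt{\kappa\check c_\ell}\;\tau,\qquad v=\frac1{\kappa\log n},\qquad\check\theta_\ell=(\check c_\ell,0,0).$$
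At scale $\rho_\ell$, the operator $\check\theta_\ell\cdot\mathcal D$ generates a Brownian motion of variance $v$.

**Test functions.** Take a smooth $\omega$ with values in $[0,1]$, supported in $[1,2/\eta]$, equal to one on $[1+\eta,1/\eta]$, and with $|\omega|_l\le C_l\eta^{-l}$. Define the even threshold functions
$$g_0(x)=\int_0^{|x|}\omega(u)\frac{du}u,\qquad g_1=\mathcal Eg_0-vg_0''.$$
They approximate $\log_+|x|$ and $1_{|x|>1}$, and $\|g_0\|+\|g_1\|\lesssim1$.

For $g=g_0,g_1$, let $f=f_0,f_1$ be the function $y\mapsto Eg(y+\sqrt v\,\mathsf N)$. Gaussian integration by parts gives $f_1=\mathcal Ef_0$. Ordinary integration by parts then gives the exact identity
$$\nu^+(f_1-f_1(0))=\beta\,\nu^+(f_0-f_0(0)).\tag{4.2}$$

**Bias correction.** Let $\mathcal J$ consist of the multi-indices $\mathbf j=(j_0,j_+,j_-)$ with $|\mathbf j|\le m$, except $(0,1,0)$ and $(0,0,1)$. Put
$$\lambda_{\ell,\mathbf j}(z)=\mathcal D^{\mathbf j}f(0)/\mathbf j!,$$
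where $\mathcal D$ is taken at scale $\rho_\ell$ and index $z$.

Let $\hat P_{\ell,\mathbf j}(z)$ be the product of $j_0$ factors $\hat c_\cdot(z)-\check c_\ell$, then $j_+$ factors $\hat a_\cdot^+(z)$, then $j_-$ factors $\hat a_\cdot^-(z)$. The factors are taken **in this order** from the successive blocks $\ell-m,\ell-m+1,\dots$. The order matters when price and volatility jump together.

Finally, define
$$S(g,z)=\sum_{m<\ell<\lfloor n/k\rfloor}\ \sum_{i=\ell k}^{(\ell+1)k-1}\Big[g(\Delta_iX/\rho_\ell)-\sum_{\mathbf j\in\mathcal J}\lambda_{\ell,\mathbf j}(z)\hat P_{\ell,\mathbf j}(z)\Big],$$
$$\boxed{\ \hat\beta=\frac{S(g_1,\tilde\beta)}{S(g_0,\tilde\beta)},\qquad\hat N=S(g_1,\tilde\beta).\ }$$

Until the last step of the proof, we replace $\kappa$ by a deterministic sequence satisfying
$$2-\beta+10\eta\le\kappa\le2-\beta+13\eta.\tag{4.3}$$
An omitted argument $z$ means $z=\beta$. Sums over $i$ have the range in $S$, and $\ell$ denotes the block containing increment $i$.

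### 4.2 The preliminary estimates

**Lemma 3.** With $t=\ell kh$,
$$|E_t\hat c_\ell-c_t|\le Cn^{-\beta/4-17\iota},\qquad E_t(\hat c_\ell-c_t)^2+E_t(\bar c_\ell-c_t)^2\le C/k,$$
$$|E_t\hat a_\ell^\pm-a_t^\pm|\le Cn^{-\beta/4+\iota},\qquad E_t|\hat a_\ell^\pm|\le C,\qquad E_t(\hat a_\ell^\pm)^2\le\frac{Cn^{2\iota}}{kp}.$$
Consequently $\|\hat c_{\ell-m}-\check c_\ell\|_{L^2}\le Cn^{-3\iota}$.

*Proof.* Lemma 2 gives
$$
\begin{aligned}
E_{ih}\frac{\Gamma_i(\chi_\pm)}{q_0\nu^+(\chi)}&=a_{ih}^\pm+O(h^H+\rho_0^{\beta/2}),\\
E_{ih}\frac{\Gamma_i(\chi_0)}{\varepsilon_0}&=c_{ih}+\rho_0^{2-\beta}\nu^+(\chi_0)a_{ih}+O(h^H+\rho_0).
\end{aligned}\tag{4.4}
$$
Within the block, $\theta_{ih}-\theta_t$ has conditional $L^2$ norm $O((kh)^H)$. The bias bounds follow from (4.1) and $\rho_0^{2-\beta/2}\le\rho_0$.

The first normalized variable in (4.4) has conditional absolute mean $O(1)$ and second moment $O(1/q_0)$. By (2.4), the second has second moment $O(1+q_0/\varepsilon_0^2)=O(1)$. Averaging divides the second moments of their centred parts by $k/C$. Together with (4.1), this gives the remaining bounds. ∎

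**Lemma 4.** Let $G_i=\{|c_{ih}-\check c_\ell|\le n^{-\iota/2}\}\in\mathcal F_{ih}$. Then $P(G_i^c)\le Cn^{7\iota-1}$. On $G_i$, Lemma 1 applies with $t=ih$, $\rho=\rho_\ell$, $j=1$ and $Q=Cq/\eta^2$.

*Proof.* The summands of $\bar c_{\ell-m-1}$ are bounded by $Cn^{2\iota}$. By Azuma's inequality, the average of their centred parts exceeds $n^{-\iota/2}/3$ in modulus with probability at most $C\exp(-n^\iota/C)$. By (4.4), their conditional means are $c_{i'h}+O(n^{-20\iota})$. By (2.1), the average of $|c_{i'h}-c_{ih}|$ exceeds $n^{-\iota/2}/3$ with probability at most $Ckhn^\iota$. This proves the first claim.

On $G_i$ we have $\check c_\ell\ge1/(2K)$. By (2.1),
$$\int_0^1|c_{(i+s)h}-c_{ih}|\,ds\le\eta/(4K)$$
outside an event of conditional probability $Ch/\eta^2$. When this holds, $\langle V^c\rangle\le(1+\eta)v$. Since $\kappa\ge(2-\beta)(1+5\eta)$, the exponential inequality gives
$$P_{ih}(|V^c|>1-\eta)\le\frac{Ch}{\eta^2}+2\exp\Big(-\frac{(1-\eta)^2\kappa\log n}{2(1+\eta)}\Big)\le\frac{Ch}{\eta^2}+2p^{1+\eta}\le\frac{Cq}{\eta^2}.$$
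Now use (2.4) with $x=\eta$. ∎

### 4.3 The main expansion

Let $M_i(g)$ be the compensated sum of $g(\Delta X_s/\rho_\ell)$ over $s\in(ih,(i+1)h]$.

**Proposition 5.** For $g\in\{g_0,g_1\}$, on $\Omega_K$,
$$S(g,\tilde\beta)=\nu^+(f-f(0))\sum_ih\rho_\ell^{-\beta}a_{ih}+\sum_iM_i(g)+o_P(\tau^{-\beta/2}).$$

*Proof.* Call a term negligible if it is $o_P(\tau^{-\beta/2})$. Any term that is $O_P(n^{\beta/4-\zeta})$ is negligible. At scale $\rho_\ell$ we have $\varepsilon\lesssim1/\log n$ and $q\lesssim h\tau^{-\beta}\le p$. Also $np=n^{\beta/2}$.

*Step 1: fluctuations.* Apply Lemma 1(c), using Lemma 4 on $G_i$ and $Q=1$ off $G_i$. The martingale
$$\sum_i\big[g(\Delta_iX/\rho_\ell)-E_{ih}g(\Delta_iX/\rho_\ell)-M_i(g)\big]$$
has variance $\lesssim\tau^{-\beta}/\log n+n^{7\iota}$. It is therefore negligible.

*Step 2: conditional means.* On $G_i$, Lemma 1(b) gives
$$|E_{ih}g(\Delta_iX/\rho_\ell)-\Pi_1g(0)|\lesssim h\tau^{-\beta}\big(h^H+\tau^{\beta/2}/\log n\big).$$
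These errors have negligible sum, because $H>\beta/4$.

Expand $\Pi_1g(0)=e^{\theta_{ih}\cdot\mathcal D}g(0)$ to order $m$ around $\check\theta_\ell$. The operators commute, and each point of the segment from $\check\theta_\ell$ to $\theta_{ih}$ gives a Lévy generator. On $G_i$ the remainder is therefore at most
$$C\|g\|(n^{-\iota/2}+\bar q)^{m+1}\lesssim n^{-2}.$$
Since $f$ is even, the two terms excluded from $\mathcal J$ add up to $qa_{ih}\nu^+(f-f(0))$. Off $G_i$ all quantities involved are $\preceq1$, and the expected number of such indices is $O(n^{7\iota})$. Thus, up to errors with negligible sum,
$$E_{ih}g(\Delta_iX/\rho_\ell)=qa_{ih}\nu^+(f-f(0))+\sum_{\mathbf j\in\mathcal J}\lambda_{\ell,\mathbf j}(\theta_{ih}-\check\theta_\ell)^{\mathbf j}.\tag{4.5}$$

*Step 3: the coefficients.* We claim that
$$|\lambda_{\ell,\mathbf j}|\preceq p\cdot p^{(j_++j_--1)_+/2}.\tag{4.6}$$
Expand $\mathcal D^{\mathbf j}f(0)=E[\mathcal D^{\mathbf j}g(\sqrt v\,\mathsf N)]$ using (2.2). A term containing some factor $q\mathcal K_\pm$ is $\preceq q\bar q^{\,j_++j_--1}$.

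Every other term involves only derivatives of $g$, which vanish on $[-1,1]$. Such a term is
$$\preceq\bar q^{\,j_++j_-}P(\sqrt v|\mathsf N|>1)\le2p\,\bar q^{\,j_++j_-}.$$
Since $\bar q\le\sqrt q$, (4.6) follows.

By (4.6), (2.1) and (4.1), we may replace $\theta_{ih}$ by $\theta_{(\ell-m)kh}$ in the last sum of (4.5). The total $L^1$ error is $\preceq np(kh)^H$, which is negligible.

*Step 4: estimating the monomials.* Fix $\mathbf j\in\mathcal J\setminus\{0\}$. Write $\hat P_{\ell,\mathbf j}=\hat y_1\cdots\hat y_{|\mathbf j|}$ in the prescribed order. Let $y_s$ be the corresponding coordinates of $\theta_{(\ell-m)kh}-\check\theta_\ell$. Then
$$\lambda_{\ell,\mathbf j}\Big(\prod_s\hat y_s-\prod_sy_s\Big)=\sum_sW_{\ell,s}(\hat y_s-y_s),\qquad W_{\ell,s}=\lambda_{\ell,\mathbf j}\prod_{s'<s}\hat y_{s'}\prod_{s'>s}y_{s'}.$$
The variable $W_{\ell,s}$ is known at the starting time $t$ of the block used for $\hat y_s$. Suppose that, for all $\ell$,
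$$\|W_{\ell,s}\|_{L^2}\le\mathsf w,\qquad\operatorname{Var}(\hat y_s\mid\mathcal F_t)\le\mathsf v/k,\qquad\|E_t\hat y_s-y_s\|_{L^2}\le\mathsf b .$$
Martingale orthogonality in $\ell$ and Cauchy–Schwarz then give
$$E\Big|k\sum_\ell W_{\ell,s}(\hat y_s-y_s)\Big|\le\mathsf w\big(\sqrt{n\mathsf v}+n\mathsf b\big).\tag{4.7}$$
Up to logarithmic factors we can take the following values.

| $\hat y_s$ estimates | $\mathsf w$ | $\mathsf v$ | $\mathsf b$ |
|---|---|---|---|
| volatility | $p$ | $1$ | $n^{-\beta/4-17\iota}$ |
| a jump intensity | $pn^{-2\iota}$ | $n^{2\iota}/p$ | $n^{-\beta/4+\iota}$ |

The last two columns follow from Lemma 3 and (2.1). The values of $\mathsf w$ follow from (4.6) by successive conditioning, in three cases.

- If $\hat y_s$ estimates volatility, so do all earlier factors. Each has conditional second moment $\preceq1$.
- If $\hat y_s$ estimates an intensity and $j_++j_-\ge2$, attach one factor $\sqrt p$ from (4.6) to each other intensity factor. Each such product has conditional second moment $O(n^{-4\iota})$.
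- If $\hat y_s$ is the only intensity factor, then $j_0\ge1$. So $W_{\ell,s}$ contains $\hat y_1=\hat c_{\ell-m}-\check c_\ell$, whose $L^2$ norm is $O(n^{-3\iota})$.

In both rows, (4.7) is $\preceq n^{\beta/4-\iota}$. This proves the proposition for $S(g,\beta)$.

*Step 5: inserting the pilot.* Let $|z-\beta|\le1/\log n$. The argument of Step 3 gives (4.6) for $\lambda_{\ell,\mathbf j}(z)$ and for its derivative in $z$. With $\mathsf a_\ell=|\hat a_\ell^+|+|\hat a_\ell^-|$, the definitions give, uniformly in $z$,
$$|\hat a_\ell^\pm(z)|+|\partial_z\hat a_\ell^\pm(z)|\preceq\mathsf a_\ell,\qquad|\hat c_\ell(z)-\hat c_\ell|+|\partial_z\hat c_\ell(z)|\preceq\sqrt p\,\mathsf a_\ell .$$
Thus each factor and its derivative have an envelope with conditional mean $\preceq1$.

The term $\mathbf j=0$ does not depend on $z$. For any other $\mathbf j\in\mathcal J$, either $j_++j_-\ge2$ and the coefficient is $\preceq p^{3/2}$, or $j_0\ge1$ and the first envelope has mean $\preceq n^{-3\iota}$. Hence
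$$E\sup_z\big|\partial_z(\lambda_{\ell,\mathbf j}\hat P_{\ell,\mathbf j})(z)\big|\preceq pn^{-3\iota}.$$
Since $\tilde\beta-\beta=O_P(n^{-\beta/4+\iota})$, we get $S(g,\tilde\beta)-S(g,\beta)=O_P(n^{\beta/4-\iota})$. ∎

### 4.4 Conclusion of the proof

Put $\Lambda_t=\int_0^ta_s((2-\beta)c_s)^{-\beta/2}ds$, so that $N_n=\tau^{-\beta}\Lambda_1$. Lemma 4 and (2.1) give
$$\tau^\beta\sum_{i<nt}h\rho_\ell^{-\beta}a_{ih}\to\Lambda_t\quad\text{in }L^1.\tag{4.8}$$
We have $|f_0-g_0|_2\lesssim v$, so $\nu^+(f_0-f_0(0))\to\nu^+(\log_+)=1/\beta$.

The functions $g^*=g_1-\beta g_0$ are dominated by $C(1+\log|x|)1_{|x|>1}$. They converge pointwise, and hence in $L^2(\nu^+)$, to $(1-\beta\log|x|)1_{|x|>1}$. This limit has norm one.

For $g=g_0,g_1,g^*$, (A2) and integration by parts give
$$\int g(x/\rho_\ell)^2F_s(dx)=\rho_\ell^{-\beta}\big[a_s\nu^+(g^2)+o(1)\big].\tag{4.9}$$
Proposition 5 now gives $\tau^\beta S(g_0,\tilde\beta)\to\Lambda_1/\beta$ and $\tau^\beta\hat N\to\Lambda_1$ in probability. By (4.2), the first term of Proposition 5 cancels in $S(g_1,\tilde\beta)-\beta S(g_0,\tilde\beta)$. Therefore
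$$\tau^{-\beta/2}(\hat\beta-\beta)=\frac\beta{\Lambda_1}\sum_i\xi_i+o_P(1),\qquad\xi_i=\tau^{\beta/2}M_i(g^*).\tag{4.10}$$

We use [10, Theorem IX.7.28] with zero reference martingale. It states that a sum of martingale differences $\xi_i$ converges stably to $\sqrt{\Lambda_1}\,\mathsf N$, with $\mathsf N$ independent of the original space, provided that for each $t$ and each bounded martingale $L$, in probability,
$$\sum_{i<nt}E_{ih}\xi_i^2\to\Lambda_t,\qquad\sum_iE_{ih}\xi_i^4\to0,\qquad\sum_{i<nt}E_{ih}[\xi_i\Delta_iL]\to0 .$$
The first condition follows from (4.8), (4.9) and (2.1). The second sum is $\lesssim\tau^\beta$.

For the third, $E_{ih}[\xi_i\Delta_iL]=\tau^{\beta/2}E_{ih}\sum_sg^*(\Delta X_s/\rho_\ell)\Delta L_s$. Split the jumps of $X$ at a fixed size $x\in(0,1)$ and use Cauchy–Schwarz for the smaller ones. The $L^1$ norm of the third sum is then at most
$$C_L\tau^{\beta/2}\|g^*\|x^{-\beta}+C\Big(E\sum_s(\Delta L_s)^21_{0<|\Delta X_s|\le x}\Big)^{1/2}.$$
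This vanishes as $n\to\infty$ and then $x\to0$. So the limit theorem holds on $\Omega_K$ for every deterministic sequence satisfying (4.3).

For two such sequences, the ratio of the thresholds is deterministic and tends to one. Written at a common scale, the two versions of $g^*$ have the same $L^2(\nu^+)$ limit. Applying (4.9) to their difference shows that the two sums in (4.10) differ by $o_P(1)$.

With probability tending to one on $\Omega_K$, the data-driven $\kappa$ is one of at most four deterministic values satisfying (4.3). So (4.10) holds for the actual estimator. Finally, the estimator does not depend on $K$, and we let $K\to\infty$. This proves Theorem 1(a). ∎

## 5. Proof of Theorem 1(b)

For bounded $u$ and large $n$, the models lie in $\mathcal C(\beta_u,H)$ with a common $K$. The expansion (4.10) is uniform, and $\Lambda_1$ converges to a positive constant. The ordinary martingale central limit theorem therefore gives a standard normal limit along every bounded sequence $u_n$. So $\hat\beta$ attains equality.

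For the lower bound, we show that the Fisher information for $u$ is at most $1+o(1)$, uniformly on $[-R,R]$. The van Trees inequality [7], with prior density $R^{-1}\cos^2(\pi u/2R)$, then bounds the maximal quadratic risk from below by
$$(1+o(1)+\pi^2/R^2)^{-1}.$$
Projecting an estimator of $u$ onto $[-R,R]$ shows that truncating the loss at $4R^2$ does not affect this bound.

Write $z=\beta_u$, $T=\sqrt{(2-\beta)\log n}$ and $p=e^{-T^2/2}=n^{\beta/2-1}$. Let $s_i^2$ and $n_i$ be the integrals of $c_t$ and of $a_t\tau_t^{-\beta}$ over the $i$th sampling interval.

The increments are independent, and $Y=\Delta_iX/s_i=\mathsf N+J$. Here $J$ is independent of $\mathsf N$ and infinitely divisible, with Lévy density
$$\lambda(x)=z|x|^{-1-z}\int_{ih}^{(i+1)h}a_t^\pm\tau_t^{-\beta}(\tau_t/s_i)^z\,dt\qquad(\pm x>0).$$
Uniformly, $\tau_t/s_i=T(1+o(1))$. Hence $\lambda(x)\le Cp|x|^{-1-z}$ and, where $\lambda>0$,
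$$\sigma(x):=\partial_z\log\lambda(x)=1/z-\log(|x|/T)+o(1).$$

Let $\mu$ be the law of $J$. Differentiating the Lévy–Khintchine formula shows that the density $\mu*\varphi$ of $Y$ has $z$-derivative $\mu*\Psi$, where
$$\Psi(y)=\int\big[\varphi(y-x)-\varphi(y)+x\varphi'(y)1_{|x|\le1/s_i}\big]\sigma(x)\lambda(x)\,dx .$$
Fix a small $\epsilon>0$ and write $\Psi=\Psi_1+\Psi_2$, with
$$\Psi_2(y)=1_{|y|>(1-\epsilon)T}\int_{|x|>1}\varphi(y-x)\sigma(x)\lambda(x)\,dx .$$

The function $\Psi_1$ has three parts, which we bound in $L^2(dy/\varphi)$.

- For $|x|\le1$, the bracket has norm $(e^{x^2}-1-x^2)^{1/2}\le x^2$. These jumps contribute norm $\preceq p$.
- For $|x|>1$, the terms in $\varphi(y)$ and $\varphi'(y)$ contribute norm $\preceq p+n^{-1/2}$.
- The rest is $\preceq p$ pointwise and is supported on $|y|\le(1-\epsilon)T$. There $1/\varphi\le Cp^{-(1-\epsilon)}$, so its squared norm is $\preceq p^{1+\epsilon}$.

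Hence $\int\Psi_1^2/\varphi\le Cpn^{-\zeta}$, with $\zeta$ depending on $\epsilon$.

By the Mecke formula for the Poisson process of jumps of $J$, the score of $Y$ equals
$$E\Big[\frac{\Psi_1(\mathsf N)}{\varphi(\mathsf N)}+\Xi\ \Big|\ Y\Big],\qquad\Xi=\sum_{\text{jumps }x,\ |x|>1}\sigma(x)1_{|x+\mathsf N|>(1-\epsilon)T}.$$
Conditioning on $\mathsf N$ gives
$$E\Xi^2\le\int_{|x|>(1-2\epsilon)T}\sigma^2\lambda+P(|\mathsf N|>\epsilon T)\int_{|x|>1}\sigma^2\lambda+\Big(\int_{|x|>1}|\sigma|\lambda\Big)^2 .$$
The first term is $n_i\beta^{-2}(1+O(\epsilon)+o(1))$. The other two are $O(pn^{-\zeta})$.

Now sum over $i$, using the inequalities of Jensen and Minkowski. We have $\sum_in_i=N_n$ and $n\cdot pn^{-\zeta}=o(N_n)$. Letting $\epsilon\to0$, the information for $z$ is at most $(1+o(1))N_n/\beta^2$. This is the required bound for $u$. ∎

## 6. Proof of Theorem 2(b)

Let $\nu(x)=\beta|x|^{-1-\beta}$. For a small constant $\epsilon>0$ put
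$$\rho=h^{2(1+H)/(4+\beta)},\qquad\delta=\epsilon\rho^{\beta/2}=\epsilon\,r_n(\beta).$$
Then $\delta\rho^2=\epsilon h^{1+H}$. Write $y=\log(\rho/|x|)$.

Let $s(y)$ be $\sqrt y$ if $\beta\ne1$, and $y$ if $\beta=1$, multiplied by a smooth cutoff. The cutoff equals one on $[1,2\log n]$, vanishes outside $[1/2,2\log n+1]$, and has derivatives bounded uniformly in $n$. The odd function $w(x)=x\,s(y)$ satisfies
$$w^2\le C\rho^2,\qquad\int w^2\nu\le C\rho^{2-\beta},\qquad|w^{(l)}(x)|\le C_l|x|^{1-l}\log n .\tag{6.1}$$

**Step 1: volatility that reacts to jumps.** Let $L$ be a symmetric stable process with Lévy density $\nu$, and let $W$ be an independent Brownian motion. Let $V_i=\delta\sum w(\Delta L_t)^2$, summed over the first half of the $i$th sampling interval. With $\psi$ the triangular probability density on $[1/2,1]$, set
$$c_t=1+h^{-1}(V_i\wedge h^{1+H})\,\psi(t/h-i)\quad\text{on }[ih,(i+1)h],\qquad X^n=\int_0^\cdot\sqrt{c_t}\,dW_t+L .$$
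The process $c$ is adapted. Moreover $0\le c-1\le4h^H$, and $c$ is Lipschitz with constant $16h^{H-1}$. Hence $|c_t-c_{t'}|\le16|t-t'|^H$, and $X^n\in\mathcal C(\beta,H)$.

Put $q=h\rho^{-\beta}\le n^{\beta/2-1}$. By (6.1), the summands of $V_i$ are at most $v_0=C\epsilon h^{1+H}$, and $EV_i\le v_0q$. The Poisson exponential formula gives $E\,q^{-V_i/v_0}\le e$. So for small $\epsilon$,
$$P(V_i>h^{1+H})\le e\,q^{1/(C\epsilon)}=o(1/n).$$
Removing the caps therefore changes the law of the observations by $o(1)$ in total variation.

Without the caps, the increments are i.i.d. with the law of $L_h+\sqrt{h+V_0}\,\mathsf N$. By the exponential formula again, they are distributed exactly as the increments of a Lévy process with triplet $(0,1,\bar\nu)$, where
$$\bar\nu=\tfrac12\nu+\tfrac12E\big[(T_{\sqrt\delta\,\mathsf N})_*\nu\big],\qquad T_t(x)=x+tw(x).$$
In this formula we replace $\mathsf N$ by $\mathsf N1_{|\mathsf N|\le\log n}$. Since $\nu(w\ne0)\le n^C$, this changes the Lévy measure, and hence the law of the process, by $o(1)$ in total variation.

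**Step 2: $\bar\nu$ is almost stable with another index.** Let $|t|\le\sqrt\delta\log n$. By (6.1), $T_t$ is a diffeomorphism of each half-line, with $T_t'=1+o(1)$ and $T_t^{(l)}(x)=O(|x|^{1-l})$.

Apply Taylor's formula in $t$ to $\int\phi(T_tx)\nu(x)\,dx$, for smooth $\phi$ with compact support away from zero, and integrate by parts. The density of $(T_t)_*\nu$ is
$$\sum_{l=0}^3\frac{(-t)^l}{l!}(w^l\nu)^{(l)}+\int_0^t\frac{(t-u)^3}6\Big[\frac{w^4\nu}{T_u'}\circ T_u^{-1}\Big]^{(4)}du .$$
By (6.1), the remainder is $O(t^4\log^4n)\,\nu$. The odd terms vanish on averaging over $\mathsf N$. Direct differentiation gives
$$(w^2\nu)''=\nu\cdot(\partial_y+\beta)(\partial_y+\beta-1)s^2 .$$
Therefore, uniformly in $x$,
$$\bar\nu/\nu=1+\tfrac\delta4(\partial_y+\beta)(\partial_y+\beta-1)s^2+O(\delta^2\log^4n).\tag{6.2}$$

For $1\le y\le2\log n$, the middle term equals $\delta(\mu_1y+\mu_0)$ for constants $\mu_0,\mu_1$. Here $\mu_1=\beta(\beta-1)/4$ if $\beta\ne1$, and $\mu_1=1/2$ if $\beta=1$. In both cases $\mu_1\ne0$.

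Define $\nu'=\nu\,e^{\delta(\mu_1y+\mu_0)}$. This is a symmetric stable Lévy density of index
$$\beta_n=\beta+\mu_1\delta,$$
and its tail constants tend to one. By (6.2),
$$|\bar\nu-\nu'|\le C\delta^2(\log n)^4\,\nu\qquad\text{for }1\le y\le2\log n .\tag{6.3}$$

**Step 3: large jumps.** Let $x_n=\rho^2n^{\zeta}$ with $\zeta>0$ small and fixed. For $y\le1$, we have $\bar\nu/\nu=1+O(\delta)$ and
$$\big|\sqrt{\nu'/\nu}-1\big|\le C\delta(1+|y|)e^{C\delta|y|}.$$
Using this for $|x|\ge\rho/e$ and (6.3) for smaller $|x|$,
$$\int_{|x|>x_n}\big(\sqrt{\bar\nu}-\sqrt{\nu'}\big)^2\le C\delta^2\rho^{-\beta}+C\delta^4(\log n)^8x_n^{-\beta}=C\epsilon^2+o(1).$$
The total variation distance between two Poisson processes is at most the $L^2$ distance between the square roots of their intensities. So the jumps above $x_n$ contribute at most $C\epsilon+o(1)$.

**Step 4: small jumps.** Put $c'=1+\int_{|x|\le x_n}x^2(\bar\nu-\nu')\,dx$, which tends to one. Let $\tilde X^n$ have triplet $(0,c',\nu')$. Then $\tilde X^n\in\mathcal C(\beta_n,H)$.

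Remove the jumps above $x_n$ from both processes and interpolate linearly between the two triplets. Let $\pi_t$, $0\le t\le1$, be the resulting density of one increment. The variances match and the measures are symmetric. Taylor's formula therefore gives
$$\|\partial_t\pi_t\|_{L^1}\le Ch\,\|\pi_t^{(4)}\|_{L^1}\int_{|x|\le x_n}x^4|\bar\nu-\nu'|\,dx .$$
The Gaussian component gives $\|\pi_t^{(4)}\|_{L^1}\le Ch^{-2}$.

By (6.3), and a direct bound where $y>2\log n$, the last integral is at most
$$C\rho^{8-\beta}n^{4\zeta}\log^4n+Cn^{-4}.$$
Since $\rho\le h^{2/(4+\beta)}$ and $8-\beta>4+\beta$, this is $o(h^2)$ for small $\zeta$. So the distance is $o(1/n)$ per increment.

The total distance between the laws of the observations is at most $C\epsilon+o(1)$. This is below $1/3$ for small $\epsilon$, while $|\beta_n-\beta|=|\mu_1|\epsilon\,r_n(\beta)$. ∎

## 7. Proof of Theorem 3

The claimed rate is $\tau^{2-r}$.

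**Upper bound.** Put $\rho=\sqrt{8A}\,\tau$, $g(x)=\rho^2\chi_0(x/\rho)$ and $\hat C=\sum_ig(\Delta_iX)$. Let $Y_t=X_t-X_{ih}$ on the $i$th sampling interval. By Itô's formula, $\hat C-C_1$ is a martingale term of variance $O(\rho^2)$ plus
$$\int_0^1\Big[b_tg'(Y_t)+c_t\big(\tfrac12g''(Y_t)-1\big)+\int\big(g(Y_t+x)-g(Y_t)-xg'(Y_t)1_{|x|\le1}\big)F_t(dx)\Big]dt .$$

The drift term is $O(\rho)$. For $|x|\le1$, the jump integrand is at most $C\min(x^2,\rho|x|)\le C\rho^{2-r}|x|^r$ in modulus. For $|x|>1$ it is $O(\rho^2)$.

The middle term is bounded and vanishes when $|Y_t|\le\rho$. Splitting the jumps at $\rho$, as for (2.4), gives
$$P(|Y_t|>\rho)\le2/n+Ch\rho^{-r}\le C\rho^{2-r}.$$
Hence $E|\hat C-C_1|\le C\tau^{2-r}$, uniformly over $\mathcal S_A^r$.

**Lower bound.** Put $p=h\tau^{-r}$ and $u=\frac12\sqrt{\log(1/p)}$. Let $X^{(1)}$ be a standard Brownian motion plus independent jumps of size $\pm u\sqrt h$, with symmetric signs. In each sampling interval, the jump intensity is $-n\log(1-p)$ until the first jump, and zero afterwards.

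Then $\int|x|^rF_t(dx)\le2$ and $C_1=1$. The increments divided by $\sqrt h$ are i.i.d. with density
$$f=(1-p)\varphi+\tfrac p2\big[\varphi(\cdot-u)+\varphi(\cdot+u)\big].$$

Let $T$ be the increasing map for which $T(\mathsf N)$ has density $f$. We show that $T'\le C$ uniformly in $n$.

The function $J(s)=s\sqrt{1+\log(1/s)}$ is increasing and subadditive on $(0,1]$. The Gaussian tail $\bar\Phi$ satisfies $J(\bar\Phi(x))\asymp\varphi(x)$ for $x\ge0$. Hence, for $x=T(z)\ge0$,
$$T'(z)f(x)=\varphi(z)\le CJ\big(\bar\Phi(x)+p\bar\Phi(x-u)\big)\le C\varphi(x)+CJ\big(p\bar\Phi(x-u)\big).$$
If $x\le2u$, the last term is at most $CJ(p)\le C\sqrt p\le C\varphi(x)$. If $x>2u$, then $\bar\Phi(x-u)\le\varphi(x-u)/u$, and so
$$J\big(p\bar\Phi(x-u)\big)\le pJ\big(\bar\Phi(x-u)\big)+2up\,\bar\Phi(x-u)\le Cp\,\varphi(x-u).$$
In both cases $T'(z)f(x)\le Cf(x)$. Symmetry covers $z<0$.

Now use Bass's embedding [3]. The martingale $E[T(W_1)\mid\mathcal F_s]$, $0\le s\le1$, is continuous and starts at zero. Its volatility $E[T'(W_1)\mid\mathcal F_s]$ is bounded by $C$. Concatenating $n$ independent rescaled copies gives a continuous martingale $X^{(2)}$ with bounded volatility. Its observations have **exactly** the same law as those of $X^{(1)}$.

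The integrated volatility of $X^{(2)}$ is an average of $n$ bounded i.i.d. variables with mean $\int x^2f=1+pu^2$. It therefore equals $1+pu^2+O_P(n^{-1/2})$. For $r\ge1$,
$$pu^2\asymp\tau^{2-r}\gg n^{-1/2}.$$
So every estimator has error at least $pu^2/3$, with probability at least $1/2-o(1)$, under one of the two models. Multiplying both processes by a small constant places them in $\mathcal S_A^r$. ∎
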